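\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathtools}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W_2}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Exponential convergence of fourth-order Wasserstein gradient flows with convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energies $\int|\nabla u^\alpha|^p$ with $1<p<\infty$ and $1/p\le\alpha\le1$. For $p=2$ they generate the Matthes--McCann--Savar\'e family of fourth-order equations, which joins the quantum drift-diffusion equation to the thin-film equation. These equations lack geodesic convexity, and for $\alpha>1/2$ the known proofs of their global exponential convergence require quadratic confinement. We remove this restriction in every dimension. For any $\lambda$-convex confinement and any convex interaction kernel, we prove a Polyak--\L ojasiewicz inequality with the sharp constant $\lambda$, linear convergence of the Jordan--Kinderlehrer--Otto scheme for every step size, and decay at rate $e^{-2\lambda t}$ for its limits. The main step is to show that any two measures admit a coupling, in general not optimal, along which the energy satisfies the displacement convexity inequality. Flat convexity reduces this to a comparison of three ground states with free boundaries, which we obtain from a maximum principle.
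\end{abstract}
\maketitle

\section{Introduction}

We study the minimization, over probability measures on $\R^d$, of the energy
\begin{equation}\label{eq:E}
\mathcal E(\mu)\coloneqq F(\mu)+\int V\dd\mu+\frac12\iint K(x-y)\,\mu(\mathrm dx)\mu(\mathrm dy),
\qquad F(\mu)\coloneqq\frac1{p\alpha}\int|\nabla u^\alpha|^p\dd x,
\end{equation}
where $u$ is the density of $\mu$, $V$ is a confining potential and $K$ is an interaction kernel. When $p=2$, the functional $F$ is a multiple of the Fisher information for $\alpha=1/2$ and is the Dirichlet energy for $\alpha=1$. The first case arises in semiconductor modelling and the second in lubrication theory; see \cite{GST,MMS}.

\subsection{The JKO scheme and the gradient flow}
Given a step size $\tau>0$ and $\mu^0$ of finite energy, the Jordan--Kinderlehrer--Otto (JKO) scheme \cite{JKO} selects
\begin{equation}\label{eq:JKO}
\mu^{n+1}\in\argmin_{\mu\in\cP_2(\R^d)}\Big\{\mathcal E(\mu)+\frac1{2\tau}\cW^2(\mu,\mu^n)\Big\}.
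\end{equation}
It is the implicit time discretization of
\begin{equation}\label{eq:PDE}
\partial_tu=\nabla\cdot\Big(u\nabla\big(-u^{\alpha-1}\Delta_pu^\alpha+V+K*u\big)\Big),
\end{equation}
where $\Delta_pv=\nabla\cdot(|\nabla v|^{p-2}\nabla v)$. For $p=2$ and $\alpha=1$, this is the thin-film equation with linear mobility.

\subsection{Connection to displacement convexity}
Suppose that $V$ is $\lambda$-convex with $\lambda>0$ and that $K$ is convex. If $F$ is replaced by the entropy, then $\mathcal E$ is $\lambda$-convex along Wasserstein geodesics \cite{McC}, and its gradient flow converges exponentially \cite{AGS}. This argument is unavailable for \eqref{eq:PDE}, since neither the Dirichlet energy nor the Fisher information is geodesically convex \cite{CS}.

Matthes, McCann and Savar\'e \cite{MMS} nevertheless proved exponential convergence for $p=2$, $1/2\le\alpha\le1$, $K=0$ and $V=\lambda|x|^2/2$. They use an identity that expresses $\mathcal E$ through a geodesically convex entropy and its dissipation. The identity comes from scaling and from the explicit form of the equilibrium, and it is lost when $V$ is not quadratic. To our knowledge, it has remained open whether uniform convexity of $V$ is enough for exponential convergence when $\alpha>1/2$, even for the thin-film equation.

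We show that it is. The last two terms in \eqref{eq:E} are convex along the interpolation induced by \emph{any} coupling, so it suffices to find \emph{one} coupling that suits $F$. We find it by duality, using the convexity of $F$ under mixtures (flat convexity).

\subsection{Our contribution}
The following results hold for all $d\ge1$, $1<p<\infty$ and $1/p\le\alpha\le1$.
\begin{itemize}
\item In Theorem \ref{thm:coupling}, we prove that $F$ satisfies the displacement convexity inequality along a suitable coupling of any two measures.
\item In Theorem \ref{thm:PL}, we prove that $\mathcal E$ has a unique minimizer and satisfies the Talagrand and Polyak--\L ojasiewicz (PL) inequalities with constant $\lambda$.
\item In Theorem \ref{thm:conv}, we prove that each step of \eqref{eq:JKO} reduces the energy gap by the factor $(1+\lambda\tau)^{-2}$, and that the limits of the scheme converge at rate $e^{-2\lambda t}$. All these constants are sharp.
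\end{itemize}
For $p=2$ and $\alpha>1/2$, Proposition \ref{prop:weak} identifies the limits as weak solutions of \eqref{eq:PDE} when $V$ and $K$ have bounded Hessians. It also gives exponential convergence of $\nabla u^\alpha$ in $L^2$ when $K=0$.

\subsection{Related works}
For the thin-film equation with quadratic confinement, entropy decay in dimension one is due to Carrillo and Toscani \cite{CT}, and all dimensions are covered in \cite{MMS}. Finer results for the same potential appear in \cite{CU,SW,Buk}. Parsch \cite{Par} departs from the exact structure by adding a small second-order diffusion in dimension one, and treats it as a perturbation. Our argument needs neither smallness nor an explicit equilibrium.

The endpoint $(p,\alpha)=(2,1/2)$ is special, because ground states then solve a linear Schr\"odinger equation. Gianazza, Savar\'e and Toscani \cite{GST} treat potentials whose ground state is uniformly log-concave, and convex potentials have log-concave ground states by \cite{BL}. We therefore claim no novelty for the decay at this endpoint when $K=0$. Corollary \ref{cor:BM}\,(1) also goes back to \cite{BL} in this case.

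Our comparison of ground states belongs to the line of concavity maximum principles of Korevaar \cite{Kor} and Kennington \cite{Ken}, and of Minkowski combinations of solutions \cite{Bor,Sal}. The power of the solution that we use is Kennington's power for concave weights; see \cite{GS} for the $p$-Laplacian. Those results concern positive solutions in prescribed domains. Here the weights change sign, the supports are free and need not be convex, and the mass is constrained. We handle critical points with a penalty of high order, as in \cite{JLM}.

Deducing a PL inequality from a Pr\'ekopa--Leindler inequality is an idea of Bobkov and Ledoux \cite{BoL}. Non-optimal couplings were used for entropy inequalities in \cite{AL}. Linear convergence of JKO steps without geodesic convexity, obtained by combining the optimality of a step with a PL-type inequality, is due to \cite{LMSS,ZC}. We follow \cite{ZC} to get the sharp factor.

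\section{Preliminaries and assumptions}

\subsection{Notation}
We write $\cP(\R^d)$ for the probability measures with the narrow topology, $\cP_2(\R^d)$ for those with finite second moment, and $\cW$ for the quadratic Wasserstein distance. Absolutely continuous measures are identified with their densities. The set of couplings of $\mu_0$ and $\mu_1$ is $\Gamma(\mu_0,\mu_1)$. For $s\in(0,1)$ we put
\[
s_0=1-s,\qquad s_1=s,\qquad m_s(x_0,x_1)=s_0x_0+s_1x_1 .
\]
The functional $F$ is given by \eqref{eq:E} for non-negative integrable $u$ of any mass with $u^\alpha\in W^{1,p}(\R^d)$, and is $+\infty$ for all other measures. We set $p'=p/(p-1)$. The slope of $\mathcal E$ is
\[
|\partial\mathcal E|(\mu)\coloneqq\limsup_{\cW(\nu,\mu)\to0}\frac{(\mathcal E(\mu)-\mathcal E(\nu))_+}{\cW(\nu,\mu)} .
\]
The classical results that we use are stated as (A1)--(A6) in Appendix \ref{app}.

\begin{assumption}[Exponents]\label{ass:exp}
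We have $1<p<\infty$ and $1/p\le\alpha\le1$.
\end{assumption}

\begin{assumption}[Convexity of the potentials]\label{ass:pot}
The functions $V,K:\R^d\to\R$ are such that $V-\lambda|x|^2/2$ is convex for some $\lambda>0$, and $K$ is convex and even.
\end{assumption}

Under Assumption \ref{ass:exp}, $F$ is flat-convex and narrowly lower semi-continuous (Lemmas \ref{lem:flat} and \ref{lem:lsc}). Assumption \ref{ass:pot} gives $V\ge\lambda|x|^2/4-C$ and $K\ge K(0)$. Hence each term of $\mathcal E$ is narrowly lower semi-continuous, and the sublevel sets of $\mathcal E$ are narrowly compact, with bounded second moments. In particular, $\mathcal E$ has a minimizer, and so does each step of \eqref{eq:JKO}. The full energy $\mathcal E$ need not be flat-convex.

\begin{definition}[Limit curve]
Let $\mu_\tau(t)=\mu^{\lceil t/\tau\rceil}$. A limit curve is a curve $\mu(t)$ such that $\mu_{\tau_j}(t)\to\mu(t)$ narrowly for every $t\ge0$, along some sequence $\tau_j\to0$.
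\end{definition}

Summing the inequalities that define \eqref{eq:JKO} gives
\begin{equation}\label{eq:sum}
\sum_{n\ge0}\cW^2(\mu^{n+1},\mu^n)\le2\tau\big(\mathcal E(\mu^0)-\inf\mathcal E\big),
\end{equation}
so limit curves exist by \cite[Proposition 3.3.1]{AGS}.

\section{Main results}

The proofs have four steps.
\begin{enumerate}
\item We compare the ground states of three linearly perturbed problems pointwise (Proposition \ref{prop:three}).
\item Integrating in the mass turns this into an inequality for ground state energies (Proposition \ref{prop:energy}).
\item Flat convexity and Kantorovich duality then produce a good coupling (Theorem \ref{thm:coupling}).
\item The coupling gives the PL inequality and the rates (Theorems \ref{thm:PL} and \ref{thm:conv}).
\end{enumerate}

\begin{theorem}[Convexity along a coupling]\label{thm:coupling}
Let Assumption \ref{ass:exp} hold. For all $\mu_0,\mu_1\in\cP(\R^d)$ and $s\in(0,1)$, there exists $\pi\in\Gamma(\mu_0,\mu_1)$ such that
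\begin{equation}\label{eq:coupling}
F\big((m_s)_\#\pi\big)\le(1-s)F(\mu_0)+sF(\mu_1).
\end{equation}
\end{theorem}

The coupling may depend on $s$, and by \cite{CS} it cannot in general be the optimal one. No concavity is required of the two densities.

\begin{corollary}[Pr\'ekopa--Leindler and Brunn--Minkowski forms]\label{cor:BM}
Let Assumption \ref{ass:exp} hold.
\begin{enumerate}
\item For Borel $U:\R^d\to(-\infty,\infty]$ bounded below, put $e(U)=\inf_{\mu\in\cP(\R^d)}\{F(\mu)+\int U\dd\mu\}$. If three such functions satisfy $U(m_s(x_0,x_1))\le s_0U_0(x_0)+s_1U_1(x_1)$ for all $x_0,x_1$, then $e(U)\le s_0e(U_0)+s_1e(U_1)$.
\item Put $N(X)=F(\mathrm{Law}\,X)^{-1/(p+d(p\alpha-1))}$. Any two laws with finite $F$ have a coupling $(X,Y)$ such that $N(X+Y)\ge N(X)+N(Y)$.
\end{enumerate}
\end{corollary}

For (1), integrate the hypothesis against the coupling of Theorem \ref{thm:coupling}. For (2), note that $N(cX)=cN(X)$ for $c>0$, and apply the theorem to $X/N(X)$ and $Y/N(Y)$ with $s=N(Y)/(N(X)+N(Y))$.

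\begin{theorem}[Talagrand and PL inequalities]\label{thm:PL}
Let Assumptions \ref{ass:exp} and \ref{ass:pot} hold. Then $\mathcal E$ has a unique minimizer $\mu_*=u_*\dd x$, and every $\mu$ with $\mathcal E(\mu)<\infty$ satisfies
\begin{equation}\label{eq:PL}
\frac\lambda2\cW^2(\mu,\mu_*)\le\mathcal E(\mu)-\mathcal E(\mu_*)\le\frac1{2\lambda}|\partial\mathcal E|^2(\mu).
\end{equation}
\end{theorem}

From now on, $\mathcal G(\mu)\coloneqq\mathcal E(\mu)-\mathcal E(\mu_*)$ denotes the energy gap.

\begin{theorem}[Convergence of the scheme and of the flow]\label{thm:conv}
Let Assumptions \ref{ass:exp} and \ref{ass:pot} hold, and let $\mathcal E(\mu^0)<\infty$.
\begin{enumerate}
\item For every $\tau>0$ and every choice of minimizers in \eqref{eq:JKO},
\[
\frac\lambda2\cW^2(\mu^n,\mu_*)\le\mathcal G(\mu^n)\le(1+\lambda\tau)^{-2n}\,\mathcal G(\mu^0).
\]
\item Every limit curve $\mu(t)=u(t)\dd x$ satisfies
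\[
\frac\lambda2\cW^2(\mu(t),\mu_*)\le\mathcal G(\mu(t))\le e^{-2\lambda t}\,\mathcal G(\mu^0).
\]
Moreover, $u(t)\to u_*$ in $L^1$ and $\nabla u(t)^\alpha\to\nabla u_*^\alpha$ in $L^p$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Let $V=\lambda|x|^2/2$. Centering a measure with mean $b$ lowers its energy by $\lambda|b|^2/2$. Thus $\mu_*$ is centered and $\mathcal G(\mu)\ge\lambda|b|^2/2$, with equality for the translates of $\mu_*$. Also, $\cW$ is at least the distance between the means. It follows that one step of \eqref{eq:JKO} sends the translate of $\mu_*$ by $b$ to its translate by $b/(1+\lambda\tau)$. For these measures, the estimates in Theorems \ref{thm:PL} and \ref{thm:conv} are equalities.
\end{remark}

\begin{remark}[Scope]
The proof uses flat convexity, so it says nothing about exponents outside Assumption \ref{ass:exp}. We identify limit curves with weak solutions of \eqref{eq:PDE} only in the setting of the next section, and we do not address uniqueness of weak solutions.
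\end{remark}

\section{The Matthes--McCann--Savar\'e family}

In this section $p=2$ and $1/2<\alpha\le1$. We put $c_\alpha=(2\alpha-1)/(4\alpha^2)$. The notion of weak solution and the strategy for part (2) below are those of \cite{MMS}.

\begin{proposition}\label{prop:weak}
Let Assumption \ref{ass:pot} hold, let $\mathcal E(\mu^0)<\infty$, and let $u(t)$ be a limit curve.
\begin{enumerate}
\item If $K=0$, then $c_\alpha\|\nabla u(t)^\alpha-\nabla u_*^\alpha\|_{L^2}^2\le e^{-2\lambda t}\,\mathcal G(\mu^0)$.
\item If $V,K\in C^2$ have bounded Hessians, then $v=u^\alpha\in L^2_{\rm loc}([0,\infty);H^2(\R^d))$, and for all $\varphi\in C_c^\infty((0,\infty)\times\R^d)$,
\begin{equation}\label{eq:weak}
\iint\big(-\partial_t\varphi+\nabla(V+K*u)\cdot\nabla\varphi\big)u+\iint\Delta v\,\big(v\Delta\varphi+\alpha^{-1}\nabla v\cdot\nabla\varphi\big)=0 .
\end{equation}
\end{enumerate}
\end{proposition}

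\begin{proof}
For (1), apply Lemma \ref{lem:jensen} to the mixture $(1-\varepsilon)u_*+\varepsilon u$. Its energy is at least $\mathcal E(u_*)$, so
\[
0\le\varepsilon\,\mathcal G(u)-c_\alpha\varepsilon(1-\varepsilon)\|\nabla u^\alpha-\nabla u_*^\alpha\|_{L^2}^2 .
\]
Divide by $\varepsilon$, let $\varepsilon\to0$ and use Theorem \ref{thm:conv}. We prove (2) in three steps.

\emph{Step 1.} The entropy $H(u)=\int u\log u$ is bounded above and below on sublevel sets of $\mathcal E$, by Lemma \ref{lem:lsc} and the bound on second moments. Write $\mu=\mu^{n+1}$, $v=(u^{n+1})^\alpha$ and $\mu_r=e^{r\Delta}\mu$. Replacing $\mu$ by $\mu_r$ increases the last two terms of $\mathcal E$ by at most $Cr$. Using $\mu_r$ as a competitor in \eqref{eq:JKO}, together with (A6) and Lemma \ref{lem:jensen}, we get
\[
c_\alpha\big(\|\nabla v\|_{L^2}^2-\|e^{r\Delta}\nabla v\|_{L^2}^2\big)\le F(\mu)-F(\mu_r)\le Cr+\frac r\tau\big(H(\mu^n)-H(\mu_r)\big).
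\]
Divide by $r$ and let $r\to0$, using Plancherel's theorem on the left and lower semi-continuity of $H$ on the right. This gives
\[
2c_\alpha\tau\|D^2v\|_{L^2}^2\le C\tau+H(\mu^n)-H(\mu^{n+1}).
\]
Summing over $n$ shows that $v_\tau=u_\tau^\alpha$ is bounded in $L^2(0,T;H^2)$ for each $T$.

\emph{Step 2.} Let $\phi\in C_c^\infty(\R^d)$ and perturb $\mu^{n+1}$ by the maps $\mathrm{id}+r\nabla\phi$. The derivative of $F$ at $r=0$ is $\int\Delta v\,(v\Delta\phi+\alpha^{-1}\nabla v\cdot\nabla\phi)$. Minimality and a Taylor expansion along an optimal plan give
\begin{multline*}
\Big|\int\phi\,(u^{n+1}-u^n)+\tau\int\nabla(V+K*u^{n+1})\cdot\nabla\phi\,u^{n+1}
+\tau\int\Delta v\,(v\Delta\phi+\alpha^{-1}\nabla v\cdot\nabla\phi)\Big|\\
\le\tfrac12\|D^2\phi\|_\infty\cW^2(\mu^{n+1},\mu^n).
\end{multline*}
Take $\phi=\varphi(n\tau,\cdot)$ and sum over $n$. By \eqref{eq:sum}, $u_\tau$ satisfies \eqref{eq:weak} up to an error that vanishes with $\tau$.

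\emph{Step 3.} By Lemma \ref{lem:lsc}, for each $t$ we have $u_{\tau_j}(t)\to u(t)$ in $L^1$ and $v_{\tau_j}(t)\to v(t)$ in $L^2_{\rm loc}$, with uniform bounds. Interpolation with Step 1 gives $v_{\tau_j}\to v$ in $L^2(0,T;H^1_{\rm loc})$, while $\Delta v_{\tau_j}\rightharpoonup\Delta v$ in $L^2$. Since $\nabla K$ is Lipschitz and second moments are bounded, $\nabla K*u_{\tau_j}(t)$ converges locally uniformly, with bounds independent of $t$. We can therefore pass to the limit in every term.
\end{proof}

\section{Proof of Theorem \ref{thm:PL}}

Let $\mu_*$ be any minimizer and let $\mathcal E(\mu)<\infty$. For $s\in(0,1)$, let $\pi_s\in\Gamma(\mu,\mu_*)$ be given by Theorem \ref{thm:coupling}, and put
\[
\mu_s=(m_s)_\#\pi_s,\qquad D_s^2=\int|x_0-x_1|^2\dd\pi_s .
\]
Then $\cW(\mu,\mu_*)\le D_s$ and $\cW(\mu,\mu_s)\le sD_s$. The numbers $D_s$ are bounded in terms of the second moments of $\mu$ and $\mu_*$. We integrate the convexity inequality for $V$ against $\pi_s$ and that for $K$ against $\pi_s\otimes\pi_s$, and add \eqref{eq:coupling}. The result is
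\begin{equation}\label{eq:conv}
0\le\mathcal G(\mu_s)\le(1-s)\mathcal G(\mu)-\frac\lambda2s(1-s)D_s^2 .
\end{equation}
Dividing by $1-s$ and letting $s\to1$ proves the first inequality in \eqref{eq:PL}. It also proves that the minimizer is unique.

For the second inequality we may assume $\mathcal G(\mu)>0$. Then $\mu_s\neq\mu$ by \eqref{eq:conv}, and
\[
\frac{\mathcal E(\mu)-\mathcal E(\mu_s)}{\cW(\mu,\mu_s)}\ge\frac{\mathcal G(\mu)}{D_s}+\frac\lambda2(1-s)D_s\ge\sqrt{2\lambda(1-s)\mathcal G(\mu)} .
\]
Since $\cW(\mu,\mu_s)\to0$ as $s\to0$, the claim follows.\qed

\section{Proof of Theorem \ref{thm:conv}}

\begin{proof}[Proof of Theorem \ref{thm:conv} (1)]
Fix $n$. For $h>0$ let
\[
f(h)=\min_\nu\Big\{\mathcal G(\nu)+\frac1{2h}\cW^2(\nu,\mu^n)\Big\}\le\mathcal G(\mu^n).
\]
Let $\nu_h$ be a minimizer and $d_h=\cW(\nu_h,\mu^n)$. Minimality and the triangle inequality give $|\partial\mathcal E|(\nu_h)\le d_h/h$. By \eqref{eq:PL},
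\begin{equation}\label{eq:step}
\mathcal G(\nu_h)\le\frac{d_h^2}{2\lambda h^2}.
\end{equation}
The function $f$ is concave in $1/h$, hence locally Lipschitz, and $f'(h)=-d_h^2/(2h^2)$ wherever it is differentiable. Thus \eqref{eq:step} gives $\lambda f(h)\le-(1+\lambda h)f'(h)$ almost everywhere. So $(1+\lambda h)f(h)$ is non-increasing, and $f(\tau)\le\mathcal G(\mu^n)/(1+\lambda\tau)$.

On the other hand, \eqref{eq:step} with $\nu_\tau=\mu^{n+1}$ gives $f(\tau)\ge(1+\lambda\tau)\mathcal G(\mu^{n+1})$. We combine the two bounds and iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv} (2)]
The estimates follow from part (1), lower semi-continuity and \eqref{eq:PL}. As $t\to\infty$, we have $\mu(t)\to\mu_*$ narrowly and $\mathcal E(\mu(t))\to\mathcal E(\mu_*)$. Each of the three terms of $\mathcal E$ is lower semi-continuous, so $F(\mu(t))\to F(\mu_*)$. Lemma \ref{lem:lsc} gives convergence in $L^1$ and weak convergence of $\nabla u(t)^\alpha$ in $L^p$. Since the norms converge and $L^p$ is uniformly convex, the latter convergence is strong.
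\end{proof}

\section{Ground states}

Throughout this section $1/p<\alpha\le1$, and
\[
\gamma=\frac1\alpha-1\in[0,p-1),\qquad\theta=\frac\gamma{p-1}\in[0,1),\qquad b=\frac{p+1}{p-1}>p' .
\]
Let $B$ be an open ball and let $g$ be Lipschitz on $\overline B$. A \emph{ground state} for $(B,g)$ is a minimizer of $F(u)-\int gu$ among non-negative $u$ of arbitrary mass that vanish outside $B$. Ground states exist by the direct method, because Poincar\'e's inequality gives $F(u)\ge c(\int u)^{p\alpha}$ and $p\alpha>1$. To a ground state $u$ we associate
\[
v=u^\alpha,\qquad z=v^{1-\theta},\qquad w=z^{1/b},\qquad S=\overline{\{u>0\}} .
\]
All these functions are defined on $\R^d$. We also set
\[
\mathcal Lz\coloneqq\Delta_pz+k\frac{|\nabla z|^p}z,\qquad k=\frac\gamma{1-\theta}\ge0,\qquad\kappa=(1-\theta)^{p-1}>0 .
\]
Since $(b-1)(p-1)=2$, every positive $C^2$ function $\phi$ with non-vanishing gradient satisfies
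\begin{equation}\label{eq:Lw}
\mathcal L(\phi^b)=b^{p-1}\big(\phi^2\Delta_p\phi+(2+kb)\,\phi\,|\nabla\phi|^p\big).
\end{equation}
The exponent $b$ is chosen to produce the factors $\phi^2$ and $\phi$ in this formula.

\begin{lemma}[Regularity]\label{lem:reg}
Let $u$ be a ground state for $(B,g)$.
\begin{enumerate}
\item The function $v$ is continuous on $\R^d$, is $C^1$ in $B$, and solves $\Delta_pv=-gv^\gamma$ weakly in $\{v>0\}$. On $\{z>0,\nabla z\ne0\}$, the function $z$ is $C^2$ and $\mathcal Lz=-\kappa g$.
\item If $x\in B$ and $z(x)=0$, then $z(x+\xi)=O(|\xi|^{p'})$.
\item If $x\in B$ and $g(x)>0$, then $z(x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v$ minimizes
\[
I(v)=\frac1p\int|\nabla v|^p-\alpha\int g|v|^{1+\gamma}
\]
over $W_0^{1,p}(B)$ with no sign constraint, since $I(v)=I(|v|)$. One-sided variations give
\[
\Big|\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi\Big|\le\|g\|_\infty\int v^\gamma|\varphi|\qquad\text{for all }\varphi\in W_0^{1,p}(B),
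\]
with the convention $0^0=1$. Hence $\Delta_pv=\rho$ in $B$ with $|\rho|\le\|g\|_\infty v^\gamma$, and (A1) applies. Variations supported in $\{v>0\}$ give $\rho=-gv^\gamma$ there. The chain rule yields the equation for $z$, which proves (1).

For (2), let $M(r)=\sup_{B_r(x)}v$. By (A2), $M(r)\le Cr^{p'}M(3r)^\theta$ for small $r$. Thus $T(r)=r^{-p'/(1-\theta)}M(r)$ satisfies $T(r)\le C'T(3r)^\theta$. Since $\theta<1$, iteration shows that $T$ is bounded near $0$. This is the claim.

For (3), take a ball around $x$ on which $g>0$. Increasing $v$ there lowers the second term of $I$, so $v$ is weakly $p$-superharmonic in this ball. By (A2), it is either positive or identically zero there. In the latter case, a non-zero bump $\varphi\ge0$ supported in the ball gives $I(v+\varepsilon\varphi)-I(v)=C\varepsilon^p-c\varepsilon^{1+\gamma}$ with $c>0$. This is negative for small $\varepsilon$, a contradiction.
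\end{proof}

The next lemma replaces the equation at critical points and on the free boundary.

\begin{lemma}[Flat contact]\label{lem:contact}
Let $u$ be a ground state for $(B,g)$.
\begin{enumerate}
\item If $x\in S$ and $z(x+\xi)\le z(x)+o(|\xi|^{p'})$, then $g(x)\ge0$.
\item If $x\in B$ and $z(x+\xi)\ge z(x)-o(|\xi|^{p'})$, then $g(x)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that $g\le-\delta<0$ near $x$. By the weak equation, $z$ is not constant on any open subset of $\{z>0\}$ near $x$. Hence there are points $x'$ arbitrarily close to $x$ with $z(x')>0$ and $\nabla z(x')\ne0$.

Fix $\varepsilon>0$. Choose $r$ so small that $z\le z(x)+\frac\varepsilon2(r/2)^{p'}$ on $\partial B_r(x)$. Then choose such a point $x'\in B_{r/2}(x)$ with $z(x')>z(x)-\frac\varepsilon2(r/2)^{p'}$, and put $\psi=\varepsilon|\cdot-x'|^{p'}$. On $\partial B_r(x)$ we have $z-\psi<z(x')$. So $z-\psi$ attains its maximum over $\overline{B_r(x)}$ at an interior point $y$, and $y\ne x'$ because $\nabla z(x')\ne0$.

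At this point $z(y)>\psi(y)>0$ and $\nabla z(y)=\nabla\psi(y)\ne0$. Therefore $z$ is $C^2$ near $y$ and $D^2z(y)\le D^2\psi(y)$. Consequently,
\[
\kappa\delta\le\mathcal Lz(y)\le\mathcal L\psi(y)=\big(d\,(p')^{p-1}+k\,(p')^p\big)\varepsilon^{p-1},
\]
which is false for small $\varepsilon$.

For (2), suppose that $g\ge\delta>0$ near $x$. Then $z>0$ near $x$ by Lemma \ref{lem:reg}\,(3). The same construction gives an interior minimum point $y\ne x'$ of $z+\psi$. There
\[
-\kappa\delta\ge\mathcal Lz(y)\ge\Delta_pz(y)\ge-d\,(p')^{p-1}\varepsilon^{p-1},
\]
which is again false for small $\varepsilon$.
\end{proof}

\begin{proposition}[Comparison of three ground states]\label{prop:three}
Let $B$ and $B'$ be open balls with $\overline B\subset B'$. Let $u_0,u_1$ be non-zero ground states for $(B,g_0)$ and $(B,g_1)$, and let $u$ be a ground state for $(B',g)$. Suppose that
\[
g(m_s(x_0,x_1))>s_0g_0(x_0)+s_1g_1(x_1)\qquad\text{for all }x_0,x_1\in\overline B .
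\]
Then $w(m_s(x_0,x_1))\ge s_0w_0(x_0)+s_1w_1(x_1)$ for all $(x_0,x_1)\in S_0\times S_1$.
\end{proposition}

\begin{proof}
\emph{Step 1. Penalization.} Suppose that the conclusion fails. Put $\Lambda(x_0,x_1)=s_0w_0(x_0)+s_1w_1(x_1)$ and fix $Q>\max(2,p')$. For $\varepsilon>0$, let $(x_0,x_1,y)$ maximize
\[
\Lambda(x_0,x_1)^b-z(y)-\varepsilon^{-1}|y-m_s(x_0,x_1)|^Q
\]
over $S_0\times S_1\times\overline{B'}$. From now on, $\Lambda$ and $m$ denote the values of $\Lambda$ and $m_s$ at this point. The maximum is positive, so $\Lambda^b>z(y)\ge0$ and $|y-m|^Q\le C\varepsilon$. By uniform continuity, we can fix $\varepsilon$ so small that $y\in B'$ and
\begin{equation}\label{eq:strict}
g(y)>s_0g_0(x_0)+s_1g_1(x_1).
\end{equation}
Put $P(\xi)=\varepsilon^{-1}(|y-m+\xi|^Q-|y-m|^Q)$. We vary one point at a time and use $\Lambda>0$. For small $\xi$ this gives
\begin{equation}\label{eq:touch}
z(y+\xi)\ge z(y)-P(\xi),\qquad w_i(x_i+\xi)\le w_i(x_i)+C|P(-s_i\xi)|\quad(i=0,1).
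\end{equation}
The second inequality also holds when $x_i+\xi\notin S_i$, since $w_i$ vanishes there.

\emph{Step 2. The case $y=m$.} Here $P(\xi)=O(|\xi|^Q)$. By \eqref{eq:touch} and Lemma \ref{lem:contact}, we have $g_i(x_i)\ge0$ for $i=0,1$ and $g(y)\le0$. This contradicts \eqref{eq:strict}.

\emph{Step 3. First-order conditions when $y\ne m$.} Now $\eta\coloneqq-\nabla P(0)\ne0$, and $z(y+\xi)\ge z(y)+\eta\cdot\xi-O(|\xi|^2)$. By Lemma \ref{lem:reg}\,(2), this is impossible if $z(y)=0$. Hence $z(y)>0$, $\nabla z(y)=\eta$, and $z$ is $C^2$ near $y$.

Let $J=\{i:w_i(x_i)>0\}$, which is non-empty. For $i\in J$, the point $x_i$ is interior to $S_i$, and maximality gives
\[
\nabla w_i(x_i)=q\coloneqq\frac\eta{b\Lambda^{b-1}}\ne0 .
\]
So $w_i$ is $C^2$ near $x_i$. For $i\notin J$, \eqref{eq:touch} gives $z_i(x_i+\xi)=O(|\xi|^b)$. Since $b>p'$, Lemma \ref{lem:contact}\,(1) yields
\begin{equation}\label{eq:free}
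g_i(x_i)\ge0\qquad\text{for }i\notin J .
\end{equation}

\emph{Step 4. Second-order condition.} Put $a_i=w_i(x_i)/\Lambda$, so that $s_0a_0+s_1a_1=1$. Move the three points to $(x_0+a_0\xi,\,x_1+a_1\xi,\,y+\xi)$. For small $\xi$ this is admissible, and it leaves the penalty unchanged. Let
\[
\phi(\xi)=\sum_{i\in J}s_iw_i(x_i+a_i\xi).
\]
Then $\phi^b-z(y+\cdot)$ has a local maximum at $0$. The two functions have the same gradient $\eta$ there, and $\phi(0)^b>z(y)$. As $k\ge0$, we obtain
\[
\mathcal L(\phi^b)(0)\le\mathcal Lz(y)=-\kappa g(y).
\]
On the other hand,
\[
\phi(0)=\sum_{i\in J}s_iw_i(x_i),\qquad\nabla\phi(0)=q,\qquad\phi(0)^2D^2\phi(0)=\sum_{i\in J}s_iw_i(x_i)^2D^2w_i(x_i).
\]
At a fixed non-zero gradient, $\Delta_p$ is linear in the Hessian. Hence \eqref{eq:Lw} and \eqref{eq:free} give
\[
\mathcal L(\phi^b)(0)=\sum_{i\in J}s_i\,\mathcal Lz_i(x_i)=-\kappa\sum_{i\in J}s_ig_i(x_i)\ge-\kappa\big(s_0g_0(x_0)+s_1g_1(x_1)\big).
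\]
The two bounds on $\mathcal L(\phi^b)(0)$ contradict \eqref{eq:strict}.
\end{proof}

For $U\in C(\overline B)$, define $e_B(U)=\min\{F(\mu)+\int U\dd\mu:\mu\in\cP(\overline B)\}$.

\begin{proposition}[Comparison of ground state energies]\label{prop:energy}
If $U,U_0,U_1\in C(\overline B)$ satisfy $U(m_s(x_0,x_1))\le s_0U_0(x_0)+s_1U_1(x_1)$ on $\overline B\times\overline B$, then
\[
e_B(U)\le s_0e_B(U_0)+s_1e_B(U_1).
\]
\end{proposition}

\begin{proof}
The map $e_B$ is $1$-Lipschitz for the uniform norm. Approximating $U$ from below and $U_0,U_1$ from above, we may assume that all three are Lipschitz on $\R^d$. Let $B'\supset\overline B$ be a concentric ball. For $M\ge0$, let $E_i(M)$ be the minimum of $F(u)+\int U_iu$ among densities of mass $M$ supported in $\overline B$. Define $E(M)$ in the same way with $U$ and $B'$.

These three functions are finite, and they are convex by Lemma \ref{lem:flat}. They are continuous at $0$ with value $0$, since $F\ge0$ and $F(Mu)=M^{p\alpha}F(u)$. Below, primes denote left derivatives.

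Fix $M>0$ and put $c_i=E_i'(M)$. Since $c_i$ is a subgradient of $E_i$ at $M$, a minimizer $u_i$ of mass $M$ is a ground state for $(B,c_i-U_i)$. Take any $c>s_0c_0+s_1c_1$, and let $u$ be a ground state for $(B',c-U)$. Proposition \ref{prop:three} applies. Each of $u,u_0,u_1$ is the same positive power of the corresponding $w$, so the arithmetic-geometric mean inequality gives
\[
u(m_s(x_0,x_1))\ge u_0(x_0)^{s_0}u_1(x_1)^{s_1}\qquad\text{for all }x_0,x_1\in\R^d .
\]
By (A3), $M'\coloneqq\int u\ge M$. As $u$ is a ground state, $c$ is a subgradient of $E$ at $M'$, and so $E'(M)\le c$. We conclude that
\[
E'(M)\le s_0E_0'(M)+s_1E_1'(M)\qquad\text{for all }M>0 .
\]
Integrating over $M\in(0,1)$ gives $e_{B'}(U)\le s_0e_B(U_0)+s_1e_B(U_1)$. Finally, let $B'$ shrink to $B$. By Lemma \ref{lem:lsc}, any narrow limit point of the minimizers is a competitor for $e_B(U)$ that satisfies the same bound.
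\end{proof}

\section{Proof of Theorem \ref{thm:coupling}}

We may assume that $F(\mu_0)$ and $F(\mu_1)$ are finite.

\emph{Step 1. Compact supports and $\alpha>1/p$.} Let $\overline B$ contain both supports. The functional $F$ is proper, convex and narrowly lower semi-continuous on $\cP(\overline B)$. By the Fenchel--Moreau theorem,
\[
F(\mu)=\sup_{U\in C(\overline B)}\Big\{e_B(U)-\int U\dd\mu\Big\}\qquad\text{for }\mu\in\cP(\overline B).
\]
The set $\Gamma(\mu_0,\mu_1)$ is convex and compact, and $e_B$ is concave and continuous. Hence (A5) gives
\begin{equation}\label{eq:minimax}
\min_{\pi\in\Gamma(\mu_0,\mu_1)}F\big((m_s)_\#\pi\big)=\sup_{U\in C(\overline B)}\Big\{e_B(U)-\max_{\pi\in\Gamma(\mu_0,\mu_1)}\int U\circ m_s\dd\pi\Big\}.
\end{equation}
Fix $U$ and $\varepsilon>0$. By (A4), there are $U_0,U_1\in C(\overline B)$ satisfying the hypothesis of Proposition \ref{prop:energy} such that
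\[
s_0\int U_0\dd\mu_0+s_1\int U_1\dd\mu_1\le\max_\pi\int U\circ m_s\dd\pi+\varepsilon .
\]
By that proposition, the expression in braces in \eqref{eq:minimax} is at most
\[
\sum_{i=0,1}s_i\Big(e_B(U_i)-\int U_i\dd\mu_i\Big)+\varepsilon\le s_0F(\mu_0)+s_1F(\mu_1)+\varepsilon .
\]
This proves \eqref{eq:coupling}.

\emph{Step 2. Bounded densities with compact supports and $\alpha=1/p$.} Write $F_\alpha$ to display the exponent, and put $v_i=u_i^{1/p}$. Since $u_i^\alpha=v_i^{p\alpha}$ and $v_i$ is bounded, dominated convergence gives $F_\alpha(u_i)\to F_{1/p}(u_i)$ as $\alpha\downarrow1/p$. Take the couplings of Step 1 along a sequence $\alpha_j\downarrow1/p$. By Lemma \ref{lem:lsc}, any narrow limit point satisfies \eqref{eq:coupling}.

\emph{Step 3. The general case.} Let $\chi$ be a smooth, compactly supported cutoff with $0\le\chi\le1$, equal to $1$ near the origin. Put $v_i^R=\chi(\cdot/R)\min(u_i^\alpha,R)$, and let $\mu_i^R$ be the probability measure with density proportional to $(v_i^R)^{1/\alpha}$. As $R\to\infty$, we have $v_i^R\to u_i^\alpha$ in $W^{1,p}$, and the normalizing constants tend to $1$. Hence $\mu_i^R\to\mu_i$ narrowly and $F(\mu_i^R)\to F(\mu_i)$. The couplings given by Steps 1 and 2 form a tight family. Any limit point belongs to $\Gamma(\mu_0,\mu_1)$ and satisfies \eqref{eq:coupling} by Lemma \ref{lem:lsc}.\qed

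\section{Additional lemmas}

The first lemma is well known; see for instance \cite{BF}.

\begin{lemma}[Flat convexity]\label{lem:flat}
Under Assumption \ref{ass:exp}, $F(s_0u_0+s_1u_1)\le s_0F(u_0)+s_1F(u_1)$.
\end{lemma}

\begin{proof}
With $v_i=u_i^\alpha$, the function $v=(s_0u_0+s_1u_1)^\alpha$ is a weighted $\ell^{1/\alpha}$ norm of $(v_0,v_1)$. The triangle inequality for this norm, followed by Jensen's inequality with $1/\alpha\le p$, gives
\[
|\nabla v|\le\Big(\sum_is_i|\nabla v_i|^{1/\alpha}\Big)^\alpha\le\Big(\sum_is_i|\nabla v_i|^p\Big)^{1/p}.\qedhere
\]
\end{proof}

\begin{lemma}[Compactness]\label{lem:lsc}
Let $\alpha_j\to\alpha$ in $[1/p,1]$, and let $u_j$ be probability densities with $\sup_jF_{\alpha_j}(u_j)<\infty$. Then $u_j^{\alpha_j}$ is bounded in $W^{1,p}$, and $u_j$ is bounded in $L^r$ for some $r>1$. If $u_j\to\mu$ narrowly, then $\mu$ has a density $u$, and
\[
u_j\to u\text{ in }L^1,\qquad u_j^{\alpha_j}\rightharpoonup u^\alpha\text{ in }W^{1,p},\qquad F_\alpha(u)\le\liminf_jF_{\alpha_j}(u_j).
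\]
\end{lemma}

\begin{proof}
Put $v_j=u_j^{\alpha_j}$. We have $\min(v_j,1)^p\le u_j$. The set $\{v_j>1\}$ has measure at most $1$, so $\|(v_j-1)_+\|_{L^p}\le C\|\nabla v_j\|_{L^p}$. Thus $v_j$ is bounded in $W^{1,p}$, and hence in $L^{pr}$ for some $r>1$. Since $u_j^r\le u_j+v_j^{pr}$, the sequence $u_j$ is bounded in $L^r$.

Along a subsequence, $v_j$ converges weakly in $W^{1,p}$ and almost everywhere to some $v$. Uniform integrability and tightness then give $u_j\to v^{1/\alpha}$ in $L^1$. This identifies the limit, and weak lower semi-continuity of the norm gives the last claim.
\end{proof}

\begin{lemma}[Quantitative flat convexity]\label{lem:jensen}
Let $p=2$ and $1/2<\alpha\le1$. Let $Y$ be a random probability density that either takes two values with finite $F$, or is a Gaussian translate of a fixed density with finite $F$. Then
\[
\E F(Y)-F(\E Y)\ge c_\alpha\int\Var\big(\nabla Y^\alpha(x)\big)\dd x .
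\]
\end{lemma}

\begin{proof}
For $\alpha=1$ this is immediate, so let $\alpha<1$. Put $\bar u=\E Y$ and $a=(2\alpha-1)/\alpha\in(0,1)$. At a point where $\bar u>0$, let $\xi=\nabla Y^\alpha$ and $\omega=(Y/\bar u)^{1-\alpha}$. Then $\nabla\bar u^\alpha=\E[\omega\xi]$ and $\E\omega^{1/(1-\alpha)}=1$. The H\"older and Young inequalities give
\[
\E\omega^2\le(\E\omega)^a\le\frac a2(\E\omega)^2+1-\frac a2,\qquad\text{that is,}\qquad(\E\omega)^2+\frac{\Var\omega}{1-a/2}\le1 .
\]
By two applications of the Cauchy--Schwarz inequality,
\[
|\nabla\bar u^\alpha|^2\le\big(\E\omega\,|\E\xi|+\sqrt{\Var\omega\,\Var\xi}\big)^2\le|\E\xi|^2+\Big(1-\frac a2\Big)\Var\xi=\E|\xi|^2-\frac a2\Var\xi .
\]
The resulting bound also holds almost everywhere on $\{\bar u=0\}$, where $\nabla\bar u^\alpha=0$. We integrate and divide by $2\alpha$.
\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\begin{enumerate}
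\item[(A1)] Let $B$ be a ball and let $v\in W_0^{1,p}(B)$ solve $\Delta_pv=\rho$ with $|\rho|\le C(1+|v|^{p-1})$. Then $v$ is bounded \cite[Chapter 4]{LU}, and $v\in C^{1,\beta}(\overline B)$ for some $\beta>0$ \cite{Lie}. If $\rho$ is H\"older continuous near a point where $\nabla v\ne0$, then $v$ is $C^2$ near that point, by the theory of uniformly elliptic equations \cite{LU}.
\item[(A2)] If $v\ge0$ solves $\Delta_pv=\rho$ in $B_{3r}$, then
\[
\sup_{B_r}v\le C(d,p)\Big(\inf_{B_r}v+r^{p'}\|\rho\|_{L^\infty(B_{3r})}^{1/(p-1)}\Big);
\]
see \cite{Ser}. A continuous, non-negative, weakly $p$-superharmonic function on a ball is either positive or identically zero \cite{Tru}.
\item[(A3)] (Pr\'ekopa--Leindler; see \cite{BL}.) If non-negative measurable functions satisfy $f(m_s(x_0,x_1))\ge f_0(x_0)^{s_0}f_1(x_1)^{s_1}$ everywhere, then $\int f\ge(\int f_0)^{s_0}(\int f_1)^{s_1}$.
\item[(A4)] (Kantorovich duality; see \cite[Chapter 1]{Vil}.) For a continuous function $c$ on a product of compact metric spaces, $\max_{\pi\in\Gamma(\mu_0,\mu_1)}\int c\dd\pi$ equals the infimum of $\int\varphi_0\dd\mu_0+\int\varphi_1\dd\mu_1$ over continuous $\varphi_0,\varphi_1$ with $\varphi_0(x_0)+\varphi_1(x_1)\ge c(x_0,x_1)$.
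\item[(A5)] (Minimax theorem \cite{Sion}.) Let $X$ and $Y$ be convex subsets of topological vector spaces, with $X$ compact. If $f$ is convex and continuous in $x\in X$, and concave and continuous in $y\in Y$, then $\min_X\sup_Yf=\sup_Y\min_Xf$.
\item[(A6)] (\cite[Chapter 11]{AGS}.) If $\mu,\nu\in\cP_2(\R^d)$ have finite entropy, then for $r>0$,
\[
\cW^2(e^{r\Delta}\mu,\nu)-\cW^2(\mu,\nu)\le2r\big(H(\nu)-H(e^{r\Delta}\mu)\big).
\]
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AL} G. Aishwarya and D. Li. Entropic and functional forms of the dimensional Brunn--Minkowski inequality in Gauss space. arXiv:2504.03114, 2025.
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, 2008.
\bibitem{BoL} S. G. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10, 2000.
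\bibitem{Bor} C. Borell. Greenian potentials and concavity. \emph{Math. Ann.} 272, 1985.
\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{BF} L. Brasco and G. Franzina. Convexity properties of Dirichlet integrals and Picone-type inequalities. \emph{Kodai Math. J.} 37, 2014.
\bibitem{Buk} M. Bukal. Improved equilibration rates to self-similarity for strong solutions of a thin-film and related evolution equations. arXiv:2511.06553, 2025.
\bibitem{CU} E. A. Carlen and S. Ulusoy. Localization, smoothness, and convergence to equilibrium for a thin film equation. arXiv:1006.2256, 2010.
\bibitem{CS} J. A. Carrillo and D. Slep\v cev. Example of a displacement convex functional of first order. \emph{Calc. Var. Partial Differential Equations} 36, 2009.
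\bibitem{CT} J. A. Carrillo and G. Toscani. Long-time asymptotics for strong solutions of the thin film equation. \emph{Comm. Math. Phys.} 225, 2002.
\bibitem{GS} M. Gallo and M. Squassina. Concavity and perturbed concavity for $p$-Laplace equations. arXiv:2405.05404, 2024.
\bibitem{GST} U. Gianazza, G. Savar\'e and G. Toscani. The Wasserstein gradient flow of the Fisher information and the quantum drift-diffusion equation. \emph{Arch. Ration. Mech. Anal.} 194, 2009.
\bibitem{JKO} R. Jordan, D. Kinderlehrer and F. Otto. The variational formulation of the Fokker--Planck equation. \emph{SIAM J. Math. Anal.} 29, 1998.
\bibitem{JLM} P. Juutinen, P. Lindqvist and J. J. Manfredi. On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation. \emph{SIAM J. Math. Anal.} 33, 2001.
\bibitem{Ken} A. U. Kennington. Power concavity and boundary value problems. \emph{Indiana Univ. Math. J.} 34, 1985.
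\bibitem{Kor} N. J. Korevaar. Convex solutions to nonlinear elliptic and parabolic boundary value problems. \emph{Indiana Univ. Math. J.} 32, 1983.
\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva. \emph{Linear and Quasilinear Elliptic Equations}. Academic Press, 1968.
\bibitem{LMSS} R.-A. Lascu, M. B. Majka, D. \v Si\v ska and \L. Szpruch. Linear convergence of proximal descent schemes on the Wasserstein space. arXiv preprint, 2024.
\bibitem{Lie} G. M. Lieberman. Boundary regularity for solutions of degenerate elliptic equations. \emph{Nonlinear Anal.} 12, 1988.
\bibitem{MMS} D. Matthes, R. J. McCann and G. Savar\'e. A family of nonlinear fourth order equations of gradient flow type. \emph{Comm. Partial Differential Equations} 34, 2009.
\bibitem{McC} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128, 1997.
\bibitem{Par} C. Parsch. Global exponential stability of stationary profiles in a thin film equation with second-order diffusion. arXiv:2505.08641, 2025.
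\bibitem{Sal} P. Salani. Combination and mean width rearrangements of solutions of elliptic equations in convex sets. arXiv:1311.3233, 2013.
\bibitem{SW} C. Seis and D. Winkler. Invariant manifolds for the thin film equation. arXiv:2212.02262, 2022.
\bibitem{Ser} J. Serrin. Local behavior of solutions of quasi-linear equations. \emph{Acta Math.} 111, 1964.
\bibitem{Sion} M. Sion. On general minimax theorems. \emph{Pacific J. Math.} 8, 1958.
\bibitem{Tru} N. S. Trudinger. On Harnack type inequalities and their application to quasilinear elliptic equations. \emph{Comm. Pure Appl. Math.} 20, 1967.
\bibitem{Vil} C. Villani. \emph{Topics in Optimal Transportation}. American Mathematical Society, 2003.
\bibitem{ZC} S. Zhu and X. Chen. Convergence analysis of Wasserstein proximal algorithm beyond geodesic convexity. \emph{Trans. Mach. Learn. Res.}, 2026. arXiv:2501.14993.
\end{thebibliography}

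\end{document}
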